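\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\newcommand{\arr}{\longrightarrow}
\newcommand{\G}{\Gamma}
\newcommand{\img}[1]{\mathop{\mathrm{IMG}}\left(#1\right)}
\newcommand{\xs}{X^*}
\newcommand{\xo}{X^\omega}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}

\title{Quasi-Isometries of Iterated Monodromy Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the boundary of the tree of preimages of a post-critically
finite quadratic polynomial $f\ne z^2, z^2-2$ is visible in the
large-scale geometry of the group $\img{f}$: every quasi-isometry
between two such groups induces a homeomorphism of the boundaries. We
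deduce that the core entropy of $f$, with a correction for periodic
critical points, is a quasi-isometry invariant of $\img{f}$. In
particular, a real non-renormalizable $f$ of this kind is determined by
the quasi-isometry class of its group. Every finitely generated group
quasi-isometric to $\img{f}$ has arbitrarily large finite quotients.
\end{abstract}

\section{Introduction}

V.~Nekrashevych~\cite{nek} attached to a partial self-covering $f$ a
group $\img{f}$ acting on a rooted tree. He proved that, for expanding
$f$, this action determines the dynamics of $f$ on the Julia set. The
action is an essential part of the input of his theorem. By contrast,
the boundary of a Gromov-hyperbolic group depends only on the
quasi-isometry class of its Cayley graph. This paper studies how much of
the tree, and of the dynamics, can be read from the quasi-isometry class
of $\img{f}$.

We consider post-critically finite polynomials $f(z)=z^2+c$, and we
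always assume that $c\ne 0, -2$. The two excluded polynomials have
virtually cyclic iterated monodromy groups. The \emph{core entropy}
$h(f)$, introduced by W.~Thurston, is the topological entropy of $f$ on
its Hubbard tree. For real $c$ it is the entropy of the real map.

\begin{defi}
\label{def:lambda}
If the critical point of $f$ is not periodic, we put
$\lambda(f)=e^{h(f)}$. If it is periodic of period $m$, we put
$\lambda(f)=\max\{e^{h(f)}, 2^{1/m}\}$.
\end{defi}

Our first result is that quasi-isometries have boundary values. A
quasi-isometry between $\img{f}$ and $\img{f'}$ induces a homeomorphism
between the boundaries of the two rooted trees. The construction is
compatible with composition, and left translations induce the usual
action of the group (Theorem~\ref{th:boundary}).

The main theorem is obtained by estimating the modulus of continuity of
this homeomorphism. It says that \emph{if $\img{f}$ and $\img{f'}$ are
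quasi-isometric, then $\lambda(f)=\lambda(f')$}
(Theorem~\ref{th:main}). For Misiurewicz polynomials, therefore, the core
entropy is a quasi-isometry invariant. For real non-renormalizable
parameters we get a complete classification: the groups are
quasi-isometric only if the polynomials are equal
(Corollary~\ref{cor:real}).

The boundary map also restricts the algebra of an arbitrary finitely
generated group $H$ quasi-isometric to $\img{f}$. Such a group acts
equicontinuously on the boundary of the tree, and we prove that the image
of this action is infinite. Hence $H$ has arbitrarily large finite
quotients, and \emph{no simple group is quasi-isometric to $\img{f}$}
(Theorem~\ref{th:quotients}). The same conclusion fails for products of
free groups, by the examples of M.~Burger and S.~Mozes~\cite{bm}.

Few quasi-isometry invariants have been available for these groups. All
of them are amenable~\cite{bkn}. Growth separates $\img{z^2-1}$, which
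grows exponentially~\cite{gz}, from $\img{z^2+i}$, which has intermediate
growth~\cite{bp}; see also~\cite{hm}. It cannot separate two groups of
exponential growth. Sharp estimates of the return probabilities are posed
as a problem in~\cite{mnz}, even for $\img{z^2-1}$. For \emph{isomorphisms}
of weakly branch groups, boundary maps were constructed by Y.~Lavreniuk
and V.~Nekrashevych~\cite{ln}. Their argument uses rigid stabilizers,
which have no evident meaning in coarse geometry. We do not know of an
earlier construction for quasi-isometries.

Our method uses the fact that the groups are not finitely presented. Let
$N$ be the fundamental group of the Cayley graph. We study the
non-abelian free quotients of $N$ in which all loops shorter than $R$ are
trivial. When $R$ is about $\lambda(f)^k$, every such quotient belongs to
exactly one of the $2^k$ vertices of the $k$th level of the tree
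(Proposition~\ref{pr:address}), and every vertex carries such a quotient
(Proposition~\ref{pr:xi}). A quasi-isometry changes $R$ by a bounded
factor, so it has to respect these numbers.

Several ingredients come from earlier work. The description of the groups
and the lifting endomorphism are due to L.~Bartholdi and
V.~Nekrashevych~\cite{bn}, and Lemma~\ref{l:relators} is a variant of
their computation of presentations. Finitely presented covers of
contracting groups were studied in~\cite{bgh}. That a free quotient of a
product comes from one factor is a standard device in the theory of
subdirect products~\cite{bhms}. Fundamental groups at a given scale were
used as coarse invariants of box spaces in~\cite{dk}, and the coarse
topology of infinitely presented groups is the basis of the work of
A.~Genevois and R.~Tessera on lamplighters~\cite{gt}. Reading an invariant
from an induced map of Cantor sets goes back to B.~Farb and
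L.~Mosher~\cite{fm}.

We do not obtain a full classification. We do not know whether distinct
polynomials with the same value of $\lambda$ must have different
quasi-isometry types, apart from complex conjugation. Nor do we know
whether the action in Theorem~\ref{th:quotients} has finite kernel.

\section{Preliminary definitions}

\subsection{Groups of quadratic polynomials}

Let $X=\{0,1\}$, let $\xs$ be the tree of finite words, and let $\xo$ be
its boundary. Groups act on the right. Restrictions satisfy
$(vu)^g=v^gu^{g|_v}$ and $(gh)|_v=g|_v\,h|_{v^g}$. If $g$ fixes the first
level, we say that it has restrictions $(g|_0,g|_1)$.

Let $c_1=c, c_2,\ldots,c_m$ be the post-critical points of $f$, in the
order of the orbit. We write $f(c_i)=c_{i^+}$, so that $i^+=i+1$ for
$i<m$. There are two cases.
\begin{itemize}
\item In the \emph{periodic case} $c_m=0$, $m^+=1$ and $m\ge 2$.
\item In the \emph{preperiodic case} $m^+=p+1$ for some $1\le p<m$, and
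$m\ge 3$.
\end{itemize}
The point $0$ cuts the Hubbard tree into at most two parts. We label them
by $X$ and denote by $\nu_i$ the label of the part containing $c_i$. In
the periodic case we put $\nu_m=1$. In the preperiodic case
$\nu_p\ne\nu_m$, and distinct post-critical points have distinct
itineraries.

Let $F$ be the free group on $s_1,\ldots,s_m$ in the periodic case. In
the preperiodic case let it be the free product of groups
$\langle s_1\rangle,\ldots,\langle s_m\rangle$ of order two. The elements
$s_i^{\pm1}$ are called \emph{letters}. We denote by $\|g\|$ the length of
a cyclically reduced conjugate of $g\in F$.

Define a wreath recursion on $F$ as follows. The generator $s_1$
transposes $X$, the other generators fix $X$,
\[
s_{i^+}|_{\nu_i}=s_i\qquad (1\le i\le m),
\]
and all other restrictions of generators at the first level are trivial.
Restrictions will always be regarded as elements of $F$. Let $N$ be the
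kernel of the resulting action on $\xs$, and let $G=F/N$.

We use the following results of~\cite{bn}.
\begin{itemize}
\item The group $G$ with its action is $\img{f}$, and $s_i$ is a loop
around $c_i$.
\item The group $G$ is level-transitive and weakly branch. In particular,
it is not virtually cyclic.
\item In the periodic case $N\le[F,F]$, and every element of $N$ has
trivial restrictions at all vertices of some level.
\end{itemize}
The group $G$ is amenable by~\cite{bkn}.

The inclusion $N\le[F,F]$ holds in the preperiodic case too. Indeed, for
$1\le j\le m$, count modulo $2$ the vertices $v\in X^{j-1}$ such that
$g|_v$ transposes $X$. This is a homomorphism on $G$, which is non-zero on
$s_j$ and zero on the other generators. It follows that $N$ is a free
group in both cases.

For every $v\in\xs$ we have a homomorphism
\[
\theta_v:N\arr N,\qquad \theta_v(n)=n|_v,
\]
and $\theta_{vu}=\theta_u\circ\theta_v$. For $R>0$ let $W(R)$ be the
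subgroup of $N$ generated by all $n\in N$ with $\|n\|<R$. It is normal in
$F$.

\subsection{Core entropy}

We call $i$ and $j$ \emph{separated} if $\nu_i\ne\nu_j$ and neither $c_i$
nor $c_j$ is equal to $0$. Put $\tau_0(i,j)=0$, $\tau_k(i,i)=0$, and for
$i\ne j$
\begin{equation}
\label{eq:tau}
\tau_k(i,j)=
\begin{cases}
\tau_{k-1}(i^+,1)+1+\tau_{k-1}(1,j^+) & \text{if $i,j$ are separated,}\\
\tau_{k-1}(i^+,j^+) & \text{otherwise.}
\end{cases}
\end{equation}
Thus $\tau_k(i,j)$ counts the folds of $f^k$ on the arc $[c_i,c_j]$. Let
$A$ be the matrix of the linear part of this recursion, on pairs
$i\ne j$. Thurston's algorithm states that the spectral radius of $A$ is
$e^{h(f)}$ (see~\cite{gao,tiozzo}). If $h(f)>0$, then
$\limsup_k\max_{i,j}\tau_k(i,j)^{1/k}=e^{h(f)}$.

\begin{lemma}
\label{l:lambda}
We have $1<\lambda(f)<2$. In the preperiodic case
$\tau_k(i,j)\to\infty$ for all $i\ne j$.
\end{lemma}

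\begin{proof}
In the preperiodic case $i^+\ne1$ for all $i$. So a separated pair gives
two pairs of distinct indices in~(\ref{eq:tau}). Every pair becomes
separated after boundedly many steps, since the itineraries are distinct.
Hence all $\tau_k(i,j)$ grow exponentially, and $\lambda(f)>1$. In the
periodic case $1<2^{1/m}<2$.

In a Markov partition of the Hubbard tree each edge is covered at most
twice. If the entropy were $\log 2$, some union of edges would contain its
full preimage, and hence the Julia set. This happens only for $z^2-2$.
\end{proof}

\subsection{Lifting of relations}

Define an endomorphism $\varphi$ of $F$ by
\[
\varphi(s_i)=s_{i^+}\ \text{ if }\nu_i=0,\qquad
\varphi(s_i)=s_1s_{i^+}s_1^{-1}\ \text{ if }\nu_i=1,
\]
except that $\varphi(s_m)=s_1^2$ in the periodic case. Then $\varphi(g)$
fixes the first level and has restrictions $(g,\gamma(g))$, where the
homomorphism $\gamma:F\arr E$ is as follows.
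\begin{itemize}
\item In the periodic case $E=\langle s_m\rangle$, and $\gamma(s_m)=s_m$.
\item In the preperiodic case $E=\langle s_p,s_m\rangle$ is infinite
dihedral, and $\gamma$ exchanges $s_p$ and $s_m$.
\end{itemize}
In both cases $\gamma$ kills the generators that are not in $E$. Let $B$
be the normal closure of these generators, so that $F=B\rtimes E$.

The stabilizer $F_1$ of the first level is a free product
\[
F_1=U_0*U_1*\varphi(E).
\]
Here $U_0$ is generated by the elements $\varphi(s_i)$ with
$s_i\notin E$. For each such $i$ one of $s_{i^+}$ and
$s_1s_{i^+}s_1^{-1}$ equals $\varphi(s_i)$, and the remaining ones
generate $U_1$. The restriction at $x\in X$ kills $U_{1-x}$ and maps
$U_x*\varphi(E)$ isomorphically onto $F$. Let $V_x$ be the subgroup
generated by the $\varphi(E)$-conjugates of $U_x$. The pair of
restrictions maps $V_0$ isomorphically onto $B\times1$, and $V_1$ onto
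$1\times B$.

Put $F^+=F$ in the periodic case and $F^+=[F,F]$ in the preperiodic case.
It is a finitely generated normal subgroup containing $N$. The group
$M=[F^+,F^+]$ is invariant under $\varphi$ and is killed by $\gamma$.

\begin{lemma}
\label{l:lift}
\begin{enumerate}
\item The homomorphisms $\theta_v:N\arr N$ are onto.
\item For $n\in N\cap M$ and $v\in X^k$, some conjugate of $\varphi^k(n)$
has restriction $n$ at $v$ and trivial restrictions at the other vertices
of $X^k$. This conjugate belongs to $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement it is enough to consider $v=0$. Let $n\in N$. In
the periodic case $\varphi(n)$ has restrictions $(n,1)$. In the
preperiodic case $n$ is congruent modulo $B$ to a power of $s_ps_m$, so
$\gamma(n)\equiv n^{-1}$ modulo $B$. Multiplying $\varphi(n)$ by an element
of $V_1$, we get an element with restrictions $(n,n^{-1})$. It belongs to
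$N$.

The second statement for $v=0^k$ follows by induction from
$\varphi(M)\le M\le\ker\gamma$. The general case follows by conjugation,
since $F$ is level-transitive and the stabilizer of $0^k$ restricts onto
$F$.
\end{proof}

\begin{lemma}
\label{l:relators}
There is a finite set $\R\subset N$ whose normal closure in $F$ contains
$[\ker\theta_0,\ker\theta_1]$.
\end{lemma}

\begin{proof}
We show first that the image $\overline B$ of $B$ in $G$ is finitely
generated. The following computations take place in $G$.

In the periodic case $s_j$ commutes with $s_i^{-1}s_js_i$ for all $i<j$.
For $i=1$ these elements are supported on different subtrees of the first
level. For $i>1$ either $s_i$ and $s_j$ commute, or the claim reduces to
the pair $(i-1,j-1)$. In particular $s_m$ commutes with $[s_i,s_m]$, so
that $s_m^{-r}s_is_m^r=s_i[s_i,s_m]^r$. Hence $\overline B$ is generated
by the $s_i$ and $[s_i,s_m]$ with $i<m$.

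In the preperiodic case we check that $s_ps_m$ has finite order modulo
$\overline B$, so that $\overline B$ has finite index.
\begin{itemize}
\item If $p=1$, then $s_m$ has only one non-trivial restriction at the
first level, and $(s_1s_m)^4=1$.
\item If $p\ge2$ and $m\ge p+2$, then $s_1\in B$, and $s_m$ commutes with
$s_p$ or with $s_1s_ps_1$.
\item If $p\ge 2$ and $m=p+1$, then again $s_1\in B$. For one of
$s'=s_p$ and $s'=s_1s_ps_1$, the element $s's_m$ has restrictions
$s_{p-1}s_p$ and $s_m$. The first of them is finitary, so $s's_m$ has
finite order.
\end{itemize}

The image of $V_x$ in $G$ is isomorphic to $\overline B$. Choose a finite
set $\Sigma_x\subset V_x$ that generates this image and contains the
generators of $U_x$. Let $\R$ consist of the commutators of elements of
$\Sigma_0$ with elements of $\Sigma_1$, together with relations of $G$
expressing each conjugate of an element of $\Sigma_x$ by a generator of
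$\varphi(E)$, or by its inverse, as a word in $\Sigma_x$.

Modulo $\R$, the set $\Sigma_x$ generates $V_x$. So $V_0$ and $V_1$
commute modulo $\R$, and therefore they are the normal closures of $U_0$
and $U_1$ in $F_1$. These normal closures contain $\ker\theta_1$ and
$\ker\theta_0$, respectively.
\end{proof}

\section{Schreier graphs and lengths of relations}

\subsection{Singular edges}

Let $\G_k$ be the Schreier graph of the action on $X^k$. For each vertex
$v$ and letter $t$ it has an edge $(v,t)$ from $v$ to $v^t$, whose reverse
is $(v^t,t^{-1})$. The edge is \emph{singular} if $t|_v\ne1$. For every
letter $t$ there is exactly one edge with restriction $t$. We denote its
initial vertex by $z_k(t)$, so that its terminal vertex is $z_k(t^{-1})$.
Write $e_i$ for the singular edge with restriction $s_i$. In the
preperiodic case the singular edges are loops.

Deleting the last symbol of a word is a covering $\G_k\arr\G_{k-1}$. The
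only edges between the halves $X^{k-1}0$ and $X^{k-1}1$ are the lifts of
$e_1$. The edge $e_i$ of $\G_k$ is the lift of the edge $e_{i^+}$ of
$\G_{k-1}$ that starts in the half $X^{k-1}\nu_i$.

Define spanning trees $T_k\subset\G_k$ inductively. The tree $T_0$ is a
point, and $T_k$ consists of the two lifts of $T_{k-1}$ and the lift of
$e_1$ starting in $X^{k-1}0$. Equivalently, an edge $(v,s_i)$ belongs to
$T_k$ if and only if $v$ has a prefix $ux$ with $x\in X$, $s_i|_u=s_1$ and
$s_i|_{ux}=1$. In particular, $T_k$ has no singular edges.

Let $d_k(t,t')$ be the distance between $z_k(t)$ and $z_k(t')$ in the
graph obtained from $\G_k$ by removing the singular edges. Let $D_k$ be
the largest distance in $T_k$ between two of the vertices $z_k(t)$. We
abbreviate $\lambda(f)$ to $\lambda$.

\begin{proposition}
\label{pr:growth}
We have $d_k(s_i^{\pm1},s_j^{\pm1})\ge\tau_k(i,j)$, and
\[
\limsup_{k\to\infty}\ \max_{t,t'}d_k(t,t')^{1/k}
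=\limsup_{k\to\infty}D_k^{1/k}=\lambda.
\]
\end{proposition}

\begin{proof}
The distance in $\G_k$ between the edges $e_i$ and $e_j$ is at least
$\tau_k(i,j)$. This follows by induction: a path between them projects to
a path between $e_{i^+}$ and $e_{j^+}$, and if $i,j$ are separated, then
the projection passes through $e_1$.

Consider the periodic case. By the Riemann--Hurwitz formula for $f^k$, the
generators $s_i$ have altogether $m2^k-(2^k-1)$ cycles on $X^k$. This is
the first Betti number of $\G_k$, and the cycles have no common edges.
Hence they are the only simple closed paths in $\G_k$. Each generator has
one non-trivial restriction on every level, so the cycle through $e_i$
contains no other singular edge. Its length doubles once in every $m$
levels, and is comparable to $2^{k/m}$. A simple path that joins the ends
of $e_i$ and avoids $e_i$ must run along the rest of this cycle. So the
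distance between the ends of $e_i$ is comparable to $2^{k/m}$ for large
$k$, both for $d_k$ and in $T_k$.

Together with Lemma~\ref{l:lambda}, these bounds show that the first upper
limit is at least $\lambda$ in both cases. It is at most the second one.

For $i\ne j$ let $D_k(i,j)$ be the largest distance in $T_k$ between an
end of $e_i$ and an end of $e_j$. A geodesic of $T_k$ either stays in one
half, or crosses the lift of $e_1$ once. Hence the vector of the numbers
$D_k(i,j)$ is at most $A$ times the preceding vector plus an error term.
The error is $O(1)$ in the preperiodic case. In the periodic case it is
$O(2^{k/m})$, and includes the distances between the two ends of one
singular edge. So the second upper limit is at most $\lambda$.
\end{proof}

\subsection{Lengths of restrictions and of lifts}

If $t_1\ldots t_n$ is a cyclically reduced word conjugate to $g\in F$, put
\[
\ell_k(g)=\sum_{i=1}^n d_k(t_i^{-1},t_{i+1}),\qquad t_{n+1}=t_1.
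\]

\begin{lemma}
\label{l:length}
\begin{enumerate}
\item If $w\in F$ fixes $v\in X^k$, then $\ell_k(w|_v)\le\|w\|$.
\item If $n\in N$ and $x\in X$, then
$\ell_k(\theta_x(n))\le\ell_k(n)+\|n\|$.
\item For all $g\in F$ we have $\|\varphi^k(g)\|\le(D_k+1)\|g\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We may assume that $w$ is cyclically reduced. It labels a closed path
in $\G_k$, and $w|_v$ is the sequence of restrictions of the singular
edges on this path. Between consecutive singular edges with restrictions
$t$ and $t'$ the path has at least $d_k(t^{-1},t')$ edges. By the triangle
inequality, cancellation in $w|_v$ does not increase the sum of these
numbers.

2. Send an edge $(xv,t)$ of $\G_{k+1}$ to the edge $(v,t|_x)$ of $\G_k$,
or to the vertex $v$ if $t|_x=1$. This map takes $z_{k+1}(t)$ to $z_k(t)$,
and does not take non-singular edges to singular ones. Hence
$d_k\le d_{k+1}$ and $\ell_k\le\ell_{k+1}$.

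Now join the singular edges of $\G_k$ corresponding to the letters of $n$
by shortest non-singular paths. We get a word $w$ of length
$\ell_k(n)+\|n\|$ that fixes a vertex of $X^k$ and restricts there to a
conjugate of $n$. Then $w$ restricts to a conjugate of $\theta_x(n)$ at a
fixed vertex of $X^{k+1}$, and the first statement applies.

3. Read the word $\varphi(t)$ from a vertex $0v$. Exactly one of its
letters has a non-trivial restriction at the first level, and this
restriction is $t$. The other letters are $s_1^{\pm1}$ and give edges of
$T_{k+1}$. The exceptional letter gives an edge of $T_{k+1}$ if $(v,t)$
belongs to $T_k$, and a singular edge with the same restriction if $(v,t)$
is singular.

By induction, $\varphi^k(t)$ labels a closed path at $0^k$ that consists
of edges of $T_k$ and the singular edge with restriction $t$. So after
cyclic reduction of $\varphi^k(g)$ the singular edges are joined by
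geodesics of $T_k$.
\end{proof}

\begin{lemma}
\label{l:deep}
For every $R$, the group $W(R)$ is killed by $\theta_v$ for all long
enough $v$.
\end{lemma}

\begin{proof}
The group $W(R)$ is generated by finitely many conjugacy classes of $F$,
so it is enough to consider one element $n\in N$. The periodic case is
quoted above from~\cite{bn}. In the preperiodic case
$d_k(s_i,s_j)\to\infty$ for $i\ne j$, by Lemma~\ref{l:lambda} and
Proposition~\ref{pr:growth}. By Lemma~\ref{l:length}, for long $v$ the
element $\theta_v(n)$ is trivial or conjugate to a generator. The second
possibility is excluded by $N\le[F,F]$.
\end{proof}

\section{Free quotients of the group of relations}

\subsection{Addresses}

\begin{defi}
A \emph{free quotient} of $N$ is a homomorphism $\theta$ from $N$ onto a
non-abelian free group. It \emph{has address} $v\in\xs$ if it factors
through $\theta_v$, i.e., if $\ker\theta_v\le\ker\theta$.
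\end{defi}

Prefixes of an address are addresses. If one free quotient factors through
another, it inherits the addresses of the latter.

\begin{lemma}
\label{l:unique}
A free quotient has at most one address of a given length.
\end{lemma}

\begin{proof}
Suppose that $\theta=\alpha\circ\theta_v$ also factors through $\theta_u$,
where $u\ne v$ and $|u|=|v|$. By Lemma~\ref{l:lift}, the group
$\theta_v(\ker\theta_u)$ contains $N\cap M$, and hence $[N,N]$. So
$\alpha$ kills $[N,N]$, and the image of $\theta$ is abelian, a
contradiction.
\end{proof}

\begin{proposition}
\label{pr:address}
There is a non-decreasing unbounded sequence $R_k$ with
$\limsup R_k^{1/k}\le\lambda$ such that every free quotient killing
$W(R_k)$ has an address of length $k$.
\end{proposition}

\begin{proof}
Take $\R$ from Lemma~\ref{l:relators}. Let $\R'\subset N\cap M$ be the
finite set of commutators $[r,g]$, where $r\in\R$ and $g$ runs through a
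finite generating set of $F^+$. We prove by induction on $k$ that a free
quotient $\theta$ has an address of length $k$ if it kills all
$F$-conjugates of $\varphi^j(\R')$ for $0\le j<k$. These conjugates belong
to $N$ by Lemma~\ref{l:lift}.

Let $k\ge1$. Modulo the normal closure of $\R'$, every conjugate of an
element of $\R$ is central in $F^+$, and so commutes with $N$. The group
$\theta(N)$ has trivial center. Therefore $\theta$ kills the normal
closure of $\R$.

By Lemma~\ref{l:relators}, the normal subgroups $\theta(\ker\theta_0)$ and
$\theta(\ker\theta_1)$ of $\theta(N)$ commute. A non-trivial normal
subgroup of a non-abelian free group has trivial centralizer, so one of
them is trivial. Since $\theta_x$ is onto, we get
$\theta=\theta'\circ\theta_x$ for some $x\in X$ and some free quotient
$\theta'$ of $N$.

Every conjugate of an element of $\varphi^j(\R')$ is the image under
$\theta_x$ of a conjugate of an element of $\varphi^{j+1}(\R')$, by
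Lemma~\ref{l:lift}. So $\theta'$ satisfies the hypothesis for $k-1$. If
$v$ is its address, then $xv$ is an address of $\theta$.

By Lemma~\ref{l:length} we can now take $R_k=C\max_{j\le k}(D_j+1)$, where
$C$ exceeds the lengths of the elements of $\R'$. The required growth of
$R_k$ is given by Proposition~\ref{pr:growth}.
\end{proof}

\subsection{A tree of free quotients}

The homomorphisms $\theta_v$ with $|v|=k$ need not kill all loops of
length less than $\lambda^k$. For a renormalizable polynomial there may be
much shorter relations coming from the small Julia sets. We remove them by
passing to a further quotient.

By Proposition~\ref{pr:growth} there is an infinite set
$\K\subset\mathbb N$ along which all sequences $d_k(t,t')^{1/k}$ converge,
and the largest of the limits is $\lambda$. Write $t\approx t'$ if the
limit is less than $\lambda$. This is an equivalence relation on the
letters, and it has at least two classes. Put
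\[
r_k=\min\{d_k(t,t')\;:\;t\not\approx t'\}.
\]
Then $r_k^{1/k}\to\lambda$ along $\K$.

An element $g\in F$ is called \emph{slow} if its cyclically reduced form
$t_1\ldots t_n$ satisfies $t_i^{-1}\approx t_{i+1}$ for all $i$ modulo
$n$. Equivalently, $\limsup_{k\in\K}\ell_k(g)^{1/k}<\lambda$. If $g$ is
not slow, then $\ell_k(g)\ge r_k$ for all $k$. Let $Z$ be the subgroup
generated by the slow elements of $N$, and let $\xi_v:N\arr N/Z$ be the
composition of $\theta_v$ with the quotient map.

\begin{proposition}
\label{pr:xi}
Each $\xi_v$ is a free quotient with address $v$. The quotient $\xi_{vu}$
factors through $\xi_v$. If $|v|\ge k$, then $\xi_v$ kills $W(r_k)$.
\end{proposition}

\begin{proof}
By the second statement of Lemma~\ref{l:length}, restrictions of slow
elements of $N$ are slow. So $\theta_u(Z)\le Z$, and $\xi_{vu}$ factors
through $\xi_v$. If $\|n\|<r_k$ and $|v|=k$, then $\theta_v(n)$ is slow,
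by the first statement of the same lemma. It remains to prove that $N/Z$
is a non-abelian free group.

Let $\mathcal P$ be the graph whose vertices are the classes of $\approx$,
with an edge from the class of $s_i$ to the class of $s_i^{-1}$ for every
$i$. In the preperiodic case we replace this edge by a free factor
$\langle s_i\rangle$ of a vertex group. The slow elements are the
conjugates of the elements read along closed paths of $\mathcal P$.

If we join a new vertex to every vertex of $\mathcal P$, we get a graph of
groups with fundamental group $F$. Hence $F=Q_0*Q_1*\cdots*Q_r$, where
$Q_0$ is free and $Q_1,\ldots,Q_r$ are the non-trivial fundamental groups
of the components of $\mathcal P$. The slow elements are exactly the
elliptic elements of the Bass--Serre tree $Y$ of this decomposition. The
stabilizers of the edges of $Y$ are trivial, and $N/Z$ is the fundamental
group of the graph $Y/N$. In particular, it is free.

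Suppose that $N=Z$. Then $G$ is the free product of $Q_0$ and the images
of $Q_1,\ldots,Q_r$. These images are non-trivial, because $N\le[F,F]$. If
$t\not\approx t'$, then $t^{-1}t'$ is not slow, so $Q_0\ne1$ or $r\ge2$.
Thus $G$ is cyclic or a non-trivial free product. This is impossible,
since $G$ is amenable and not virtually cyclic.

Finally, the infinite group $G$ acts freely on the edges of $Y/N$. So this
graph cannot have exactly one cycle, and the rank of $N/Z$ is at least
two.
\end{proof}

\section{Quasi-isometries}

\subsection{The boundary map}

Let $f'$ be a second polynomial. We mark the objects associated with it by
primes.

The Cayley graph of $G$ is the quotient of the Cayley tree of $F$ by $N$.
Its fundamental group is $N$, and $W(R)$ is generated by the conjugacy
classes of its closed paths of length less than $R$. A quasi-isometry
$q:G\arr G'$ extends to a map of the Cayley graphs that sends edges to
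paths of length at most some $K$. We get a homomorphism $q_*:N\arr N'$,
defined up to an inner automorphism of $N'$, such that
\begin{equation}
\label{eq:short}
q_*(W(R))\le W'(KR)\qquad\text{for all }R.
\end{equation}

Suppose that two such maps are at bounded distance. Join the two images of
each vertex by a short path. Then the two images of each edge become sides
of a closed path of bounded length. Hence the two homomorphisms agree
modulo $W'(C)$ for some $C$, up to an inner automorphism. Applying this to
the composition of $q$ with a quasi-inverse, we see that $q_*$ is onto
modulo $W'(C)$. We can choose $K$ and $C$ depending only on the groups and
the constants of $q$.

Consequently, if a free quotient $\theta$ of $N'$ kills $W'(C)$, then
$\theta\circ q_*$ is a free quotient of $N$. For $\omega\in\xo$ we denote
by $\omega_l$ its prefix of length $l$.

\begin{theorem}
\label{th:boundary}
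Every quasi-isometry $q:G\arr G'$ determines a homeomorphism
$q^\sharp:\xo\arr\xo$, from the boundary of the tree of $f'$ to the
boundary of the tree of $f$, with the following properties.
\begin{enumerate}
\item If $r'_l\ge\max\{KR_k,C\}$, then the prefix of length $k$ of
$q^\sharp(\omega)$ is an address of $\xi'_{\omega_l}\circ q_*$. In
particular, it depends only on $\omega_l$.
\item Quasi-isometries at bounded distance from each other give the same
homeomorphism, and $(q_2\circ q_1)^\sharp=q_1^\sharp\circ q_2^\sharp$.
\item The left translation by $g\in G$ gives the map
$\omega\mapsto\omega^g$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $r'_l\ge\max\{KR_k,C\}$. By Proposition~\ref{pr:xi}
and~(\ref{eq:short}), the map $\xi'_{\omega_l}\circ q_*$ is a free
quotient of $N$ that kills $W(R_k)$. By Proposition~\ref{pr:address} it
has an address of length $k$. For $l'\ge l$ the free quotient
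$\xi'_{\omega_{l'}}\circ q_*$ factors through it, and has the same
address. By Lemma~\ref{l:unique} these addresses, for different $k$, are
the prefixes of one infinite word $q^\sharp(\omega)$. This defines a
continuous map with the first property.

If $q$ is changed by a bounded amount, the kernel of
$\xi'_{\omega_l}\circ q_*$ stays the same for all large $l$. So $q^\sharp$
does not change.

The left translation by $g$ induces $n\mapsto\tilde gn\tilde g^{-1}$,
where $\tilde g\in F$ represents $g$. The element
$\theta_v(\tilde gn\tilde g^{-1})$ is the conjugate of $\theta_{v^g}(n)$
by $\tilde g|_v$. This gives the third property. In particular, the
identity gives the identity.

Let us check the composition rule for $q_1:G\arr G'$ and
$q_2:G'\arr G''$. Let $\omega'=q_2^\sharp(\omega)$, and fix $k$. By
Lemma~\ref{l:deep}, for large $l$ the homomorphism $\theta'_{\omega'_l}$
kills $W'(\max\{KR_k,C\})$, where $K$ and $C$ are the constants of $q_1$.
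Then
\[
\theta=\theta'_{\omega'_l}\circ q_{1*}
\]
is a free quotient of $N$ with an address $v$ of length $k$. The free
quotient $\xi'_{\omega'_l}\circ q_{1*}$ factors through $\theta$, so $v$
is a prefix of $q_1^\sharp(\omega')$. On the other hand,
$\xi''_{\omega_j}\circ q_{2*}$ has address $\omega'_l$ for all large $j$.
So $\xi''_{\omega_j}\circ q_{2*}\circ q_{1*}$ factors through $\theta$ as
well, and $v$ is a prefix of $(q_2\circ q_1)^\sharp(\omega)$.

It follows that a quasi-inverse of $q$ gives the inverse of $q^\sharp$.
\end{proof}

\subsection{Invariance of the entropy}

\begin{theorem}
\label{th:main}
Let $f$ and $f'$ be post-critically finite polynomials of the form
$z^2+c$, with $c\ne0,-2$. If $\img{f}$ and $\img{f'}$ are quasi-isometric,
then $\lambda(f)=\lambda(f')$.
\end{theorem}

\begin{proof}
Let $q:G\arr G'$ be a quasi-isometry. The map $q^\sharp$ is onto, and
there are more words of length $l+1$ than of length $l$. So the prefix of
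length $l+1$ of $q^\sharp(\omega)$ cannot be a function of $\omega_l$. By
the first statement of Theorem~\ref{th:boundary}, this means that
\[
r'_l<\max\{KR_{l+1},C\}
\]
for all $l$. Taking $l$th roots and passing to the limit along $\K'$, we
get $\lambda(f')\le\lambda(f)$. The opposite inequality follows by
symmetry.
\end{proof}

\section{Examples and applications}

\subsection{Computation of the invariant}

\paragraph{The basilica and the rabbits.}
Suppose that $c$ is the center of a hyperbolic component of period $m$
attached to the main cardioid. Then no pair is separated, and
$\lambda(f)=2^{1/m}$. So the groups corresponding to different periods are
not quasi-isometric. For example, $\img{z^2-1}$ is not quasi-isometric to
the group of the Douady rabbit. All these groups have exponential growth
(see~\cite{hm}).

\paragraph{The airplane.}
Here $m=3$, and only the pair $\{1,2\}$ is separated. The
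recursion~(\ref{eq:tau}) sends $\{1,2\}$ to $\{1,2\}+\{1,3\}$, sends
$\{1,3\}$ to $\{1,2\}$, and sends $\{2,3\}$ to $\{1,3\}$. So
$\lambda(f)=(1+\sqrt5)/2$.

\paragraph{The polynomial $z^2+i$.}
Here $m=3$, $p=1$ and $\nu_1=\nu_2\ne\nu_3$. The recursion sends $\{1,2\}$
to $\{2,3\}$, sends $\{2,3\}$ to $\{1,3\}+\{1,2\}$, and sends $\{1,3\}$ to
$2\{1,2\}$. So $\lambda(f)\approx1.5214$ is the real root of $x^3=x+2$.

\subsection{Real polynomials}

We call a post-critically finite parameter \emph{non-renormalizable} if it
lies in no proper small copy of the Mandelbrot set, except possibly as the
center of the copy.

\begin{corollary}
\label{cor:real}
Let $c,c'\in(-2,0)$ be post-critically finite and non-renormalizable. Then
$\img{z^2+c}$ and $\img{z^2+c'}$ are quasi-isometric if and only if
$c=c'$.
\end{corollary}

\begin{proof}
We use the following facts about the real quadratic family
(see~\cite{mt,douady}). The entropy exceeds $\log\sqrt2$ exactly to the
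left of the renormalization window of period two. There each of its level
sets is a point or a maximal renormalization window. The only
non-renormalizable post-critically finite parameter in a window is its
center.

So for $c\ne-1$ we have $e^{h(f)}>\sqrt2$. Hence $\lambda(f)=e^{h(f)}$,
and this number determines $c$. For $c=-1$ we have $\lambda(f)=\sqrt2$.
Theorem~\ref{th:main} finishes the proof.
\end{proof}

\subsection{Groups quasi-isometric to an iterated monodromy group}

\begin{theorem}
\label{th:quotients}
Let $f(z)=z^2+c$ be post-critically finite, with $c\ne0,-2$. Let $H$ be a
finitely generated group quasi-isometric to $\img{f}$. Then $H$ acts
equicontinuously on $\xo$, and the orbits of the clopen sets are finite
and of unbounded size. In particular, $H$ has arbitrarily large finite
quotients and is not simple.
\end{theorem}

\begin{proof}
Let $q:H\arr G$ be a quasi-isometry with quasi-inverse $\bar q$. For
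$a\in H$ put $q_a(g)=q(a\cdot\bar q(g))$. These are quasi-isometries of
$G$ with common constants $K$ and $C$, and $q_a\circ q_b$ is at uniformly
bounded distance from $q_{ab}$. By Theorem~\ref{th:boundary}, the maps
$q_a^\sharp$ form an equicontinuous right action of $H$ on $\xo$. By
equicontinuity, every clopen set has a finite orbit.

Take a large $l\in\K$, and let $k$ be the largest integer with
$KR_k\le r_l$. Since $\limsup R_k^{1/k}\le\lambda$ and
$r_l^{1/l}\to\lambda$, we have $k\ge l-o(l)$. Also $k\le l$, as in the
proof of Theorem~\ref{th:main}. Fix $u\in X^l$, and let $v$ be its prefix
of length $k$. Let $H_v$ be the stabilizer of the cylinder $v\xo$, and let
$I$ be its index. We will bound $I$ from below. The constants
$C_1,C_2,\ldots$ do not depend on $l$.

Since $N/Z$ is not abelian, there is $n_0\in[N,N]$ outside $Z$. By
Lemmas~\ref{l:lift} and~\ref{l:length}, there is $n\in N$ with
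$\theta_u(n)=n_0$ and
\[
L=\|n\|\le C_1(D_l+1).
\]
Represent the conjugacy class of $n$ by a closed path in the Cayley graph
of $G$, with vertices $g_1,\ldots,g_L$.

Let $a\in H_v$. The free quotient $\xi_u\circ(q_{a^{-1}})_*$ has address
$v$, by the first statement of Theorem~\ref{th:boundary}. It does not kill
$(q_a)_*(n)$, because $\xi_u(n)\ne1$ and $\xi_u$ kills the short loops by
which $(q_{a^{-1}})_*\circ(q_a)_*$ differs from an inner automorphism.
Hence
\[
\theta_v((q_a)_*(n))\ne1.
\]
Call $g\in G$ \emph{marked} if $v^g$ is an end of a singular edge of
$\G_k$. A closed path without marked vertices is killed by $\theta_v$. So
the image of our path under $q_a$ contains a marked vertex. Put
$y_i=\bar q(g_i)$. We have shown that for every $a\in H_v$ there is $i$
such that $q(ay_i)$ is within distance $C_2$ of a marked vertex.

The group $H$ is amenable, since $G$ is. Let $\Phi_j\subset H$ be a
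F{\o}lner sequence for the right multiplication. For a large enough $C_3$,
the $C_3$-neighborhoods of the sets $q(\Phi_j)$ form a F{\o}lner sequence
in $G$, and their sizes are at most $C_4|\Phi_j|$. The action on $X^k$ is
transitive, so the proportion of the marked vertices in them tends to a
limit which is at most $2m\cdot2^{-k}$. Therefore, as $j\to\infty$, at
most
\[
(C_52^{-k}+o(1))|\Phi_j|
\]
elements $y\in\Phi_j$ have $q(y)$ within distance $C_2$ of a marked
vertex.

On the other hand, $|H_v\cap\Phi_j|=(I^{-1}+o(1))|\Phi_j|$. All but
$o(|\Phi_j|)$ elements $a$ of this intersection satisfy $ay_i\in\Phi_j$
for every $i$. Each of them gives an element $y=ay_i$ as above, and each
$y$ arises at most $L$ times. Hence $I^{-1}\le C_5L2^{-k}$, and
\[
I\ge\frac{2^k}{C_1C_5(D_l+1)}\ge(2/\lambda)^{l-o(l)}.
\]
The right-hand side is unbounded, since $\lambda<2$ by
Lemma~\ref{l:lambda}.
\end{proof}

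\end{document}
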